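\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{$\ell_p$ Dimension Reduction by Entropic Lewis Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for $1<p<\infty$, $p \neq 2$, any $n$ points in $L_p$ embed into $\ell_p^k$
with distortion $1+\epsilon$ and $k=\exp(O_p((\log n)^{|1/2-1/p|}/\epsilon))$.
The exponent of $\log n$ is at most half of the best previous one for every such $p$,
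and it is always below $1/2$.
The embedding is found in randomized polynomial time, by sampling coordinates and solving one
convex program.
The analysis uses a variant of Lewis weights in which leverage scores are replaced by the
entropy production of a random walk.
It also shows that the gradients on any $n$-vertex graph are the range of a projection of
$\ell_p$ norm $O_p((\log n)^{|1/2-1/p|})$, which is optimal up to a power of $\log\log n$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Many algorithms begin by reducing the number of coordinates that represent their input.
For $\ell_p$ norms the standard way to do this is row sampling.
From a matrix $A$ with $d$ columns, one keeps a few rescaled rows so that $\norm{Ax}_p$ is nearly
preserved for every $x$.
Sampling by Lewis weights~\cite{Lewis} needs about $d^{\max(1,p/2)}$ rows~\cite{BLM,Tal90,Tal95},
and Cohen and Peng~\cite{CP} turned this into a fast algorithm.
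Other selection methods have recently removed the logarithmic factors from these
counts~\cite{RR,DK,PT}.

Often we do not need a whole subspace, but only the distances between $n$ given points.
For $p=2$, Johnson and Lindenstrauss showed that $O(\log n/\epsilon^2)$ coordinates then suffice,
and they asked what happens in other spaces~\cite[Problem 3]{JL}; see~\cite{Naor} for a survey.
Row sampling applied to the span of the points gives a dimension that is at least linear in $n$.
For $p\ne 2$, no linear map does better in general~\cite{LMN}.
For $p=1$, even nonlinear maps need $n^{\Omega(1)}$ coordinates at constant distortion~\cite{BC}.

The first subpolynomial bound for the remaining values of $p$ was obtained recently by
OpenAI~\cite{OAI}.
At any fixed distortion greater than $1$, it gives dimension $\exp(O((\log n)^{2-p}))$ for $1<p<2$
and $\exp(O((\log n)^{1-2/p}))$ for $p>2$.
These exponents approach $1$ at both ends of the range of $p$, and no efficient algorithm is
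claimed there.
Our main result is the following.

\begin{theorem}
\label{thm:main}
Let $1<p<\infty$ and $p\neq2$. There is a constant $C_p$ such that for all $0<\epsilon<1$ and
$n\ge3$, any $n$ points in $L_p$ embed with distortion at most $1+\epsilon$ into $\ell_p^k$, where
\[
k\le \exp\left(C_p\,\epsilon^{-1}(\log n)^{|1/2-1/p|}\right).
\]
For fixed $p$ and $\epsilon$, if the points are given as vectors in $\ell_p^m$, then a randomized
polynomial time algorithm finds such an embedding with probability at least $1-1/n$.
\end{theorem}

In particular, $\exp(O_{p,\epsilon}(\sqrt{\log n}))$ coordinates suffice for every $1<p<\infty$.
Figure~\ref{fig:summary} compares the bounds.

\begin{figure}[ht]
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|l|l|}
\hline
$p$ & Row sampling & Previous best~\cite{OAI} & Theorem~\ref{thm:main}\\ \hline
$1<p<2$ & $\log n$ & $(\log n)^{2-p}$ & $(\log n)^{1/p-1/2}$\\ \hline
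$p\to1$ & $\log n$ & $(\log n)^{1-o(1)}$ & $(\log n)^{1/2-o(1)}$\\ \hline
$p>2$ & $\log n$ & $(\log n)^{1-2/p}$ & $(\log n)^{1/2-1/p}$\\ \hline
\end{tabular}
\end{center}
\caption{Upper bounds on $\log k$, omitting factors that depend on $p$ and $\epsilon$}
\label{fig:summary}
\end{figure}

The exponent $|1/2-1/p|$ comes from Lewis's work.
His change of density shows that every $d$-dimensional subspace of $\ell_p$ is the range of a
projection of norm at most $d^{|1/2-1/p|}$~\cite{Lewis}.
We prove that for the gradients on a graph, the dimension can be replaced by its logarithm.
Here a gradient is a vector that lists, for some function $f$ on the vertices, the slope
$(f(x)-f(y))/d_{xy}$ along each edge $xy$ of length $d_{xy}$.

\begin{theorem}
\label{thm:projection}
Let $1<p<\infty$. For every connected graph with $n\ge3$ vertices, edge set $E$ and positive edge
lengths, there is a linear projection of $\ell_p(E)$ onto the gradients with norm at most
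$C_p(\log n)^{|1/2-1/p|}$.
For infinitely many $n$ there is a graph on which every such projection has norm at least
$c_p(\log n/\log\log n)^{|1/2-1/p|}$, where $c_p>0$.
\end{theorem}

The transpose of such a projection is a linear routing of single-commodity demands whose cost, in
the dual norm, is within the same factor of optimal.
Oblivious routing gives a factor $O(\log n)$ for this problem~\cite{ER}, and interpolating the
$\ell_2$ and $\ell_\infty$ bounds used in~\cite{OAI} gives $O((\log n)^{|1-2/p|})$.

Our proof follows the framework of~\cite{OAI}.
From that paper we take the idea of sampling coordinates at all amplitudes, cutting off the
resulting slopes, and projecting back to gradients.
We also take from it the reweighting of edges by a fixed point, and the gradual cutoff that it uses
for $p>2$.
The entropy estimate for the heat kernel is due to Gurel-Gurevich, Nachmias and
Sachdeva~\cite{GNS}, who used it to sharpen the localization bound of~\cite{SRS}.
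The main new step is an $\ell_p$ bound for the projection that pays only for the square root of this
entropy.
We combine it with an analysis of the gradual cutoff that works for all $p$.

We do not know whether Theorem~\ref{thm:main} is optimal.
Theorem~\ref{thm:projection} shows only that its projection step is nearly so.
For $p>2$, Naor and Ren~\cite{NR} proved that about $(\log n)^{p/2}$ coordinates are necessary.

Section~\ref{sec:overview} defines our weights and states the three main lemmas.
Section~\ref{sec:weights} shows that the weights exist, Section~\ref{sec:projection} bounds the
projection they define, and Section~\ref{sec:taper} analyzes the cutoff.
The algorithm and the proof of Theorem~\ref{thm:main} are in Section~\ref{sec:algorithm}.
Appendix~\ref{sec:lower} proves the lower bound in Theorem~\ref{thm:projection}.

\section{Background and Overview}
\label{sec:overview}

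Logarithms are natural unless a base is shown.
The letter $C$ denotes constants that depend only on the exponent under discussion, and may change
from line to line. We write
\[
\gamma=|1/2-1/p|,\qquad H=(\log n)^{\gamma}.
\]

Let $G=(V,E)$ be a connected graph with $n\ge3$ vertices.
Each edge has a fixed orientation $e=(x,y)$ and a length $d_e>0$.
A \emph{field} is a vector in $\R^E$, and the \emph{gradient} of $f\in\R^V$ is the field
$\nabla f(e)=(f(x)-f(y))/d_e$.
A set of \emph{weights} is a strictly positive probability vector $w$ on $E$.
It induces the probability vector $\pi_x=\frac12\sum_{e\ni x}w_e$ on $V$.
Norms and inner products are taken in $L_r(w)$ for fields and in $L_r(\pi)$ for functions on $V$.

The Laplacian $L=\nabla^*\nabla$ is given by
\[
Lf(x)=\frac1{\pi_x}\sum_{e=xy}\frac{w_e}{d_e^2}\,(f(x)-f(y)).
\]
It generates a reversible random walk, and its kernel consists of the constants.
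Negative powers of $L$ are defined to vanish on constants.
The orthogonal projection onto gradients, also called the electrical projection, is
\[
P=\nabla L^{-1}\nabla^*=2\int_0^\infty\nabla e^{-2tL}\nabla^*\,dt .
\]

Define the heat kernel by $e^{-tL}f(x)=\sum_z\pi_zK_t(x,z)f(z)$.
It is symmetric, and positive for $t>0$. For $e=(x,y)$ let
\[
D_t(e,z)=\frac{K_t(x,z)-K_t(y,z)}{d_e},\qquad M_t(e,z)=\frac{K_t(x,z)+K_t(y,z)}{2}.
\]
For every field $b$ and vertex $z$, the definitions give
\begin{equation}
\label{eq:kernel}
e^{-tL}\nabla^*b(z)=\sum_ew_eb_eD_t(e,z),\qquad \sum_ew_eM_t(e,z)=1.
\end{equation}
The entries of the matrix $P$ are therefore
\begin{equation}
\label{eq:entries}
P_{ee'}=2w_{e'}\int_0^\infty\sum_z\pi_zD_t(e,z)D_t(e',z)\,dt .
\end{equation}

The diagonal entry $P_{ee}$ is the leverage score of $e$.
These scores sum to $n-1$, and Lewis weights are weights for which $P_{ee}/w_e$ is the same on
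every edge.
We divide the integrand of the leverage score by $M_t$, which turns it into a Fisher information.
We also keep track of the absolute row sums of $P$:
\[
J_e=\int_0^\infty\sum_z\pi_z\frac{D_t(e,z)^2}{M_t(e,z)}\,dt,\qquad R_e=\sum_{e'}|P_{ee'}|.
\]
The scores $w_e(J_e+R_e)$ turn out to sum to $O(\log n)$, which suggests the following definition.

\begin{definition}
\label{def:weights}
Weights $w$ are \emph{entropic Lewis weights} if $J_e+R_e\le6\log n$ for every edge $e$.
\end{definition}

\begin{lemma}
\label{lem:existence}
For any weights $\lambda$ there are entropic Lewis weights $w\ge\lambda/2$.
This remains true if the lengths are positive continuous functions of $w$.
\end{lemma}

\begin{lemma}
\label{lem:projection}
If $w$ are entropic Lewis weights and $1<r<\infty$, then every field $b$ satisfies
$\norm{Pb}_r\le C(\log n)^{|1/2-1/r|}\norm{b}_r$.
\end{lemma}

These two lemmas give the upper bound in Theorem~\ref{thm:projection}.
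Apply them with $r=p$ and the lengths $w_e^{1/p}d_e$.
The map $(b_e)\mapsto(w_e^{-1/p}b_e)$ is an isometry from $\ell_p(E)$ onto $L_p(w)$, and it takes
the gradients for the old lengths onto the gradients for the new ones.
Conjugating $P$ by this map gives the required projection.
Its conductances are $w_e^{1-2/p}/d_e^2$, which is the usual form of a Lewis reweighting.

For dimension reduction, $G$ is the complete graph on the input points.
A coordinate of the input defines a gradient whose entries can have very different magnitudes,
and this is what prevents us from simply sampling coordinates.
We split such a gradient into overlapping pieces, each containing a limited range of magnitudes.
Fix an integer $\ell\ge1$ and let
\[
\varphi(i)=\max\left(0,\,1-\frac{|i-2\ell|}{\ell}\right),\qquad
\Phi=\sum_{i\in\Z}\varphi(i)^p .
\]
Then $\varphi(i)\ne0$ exactly when $\ell<i<3\ell$, and $\Phi\ge\max(1,2^{-p}\ell)$.
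For a field $g$ and $j\in\Z$, define the \emph{tapered} field
\[
g^{(j)}(e)=\varphi\bigl(\lfloor\log_2|g(e)|\rfloor+j\bigr)\,g(e),
\]
with $g^{(j)}(e)=0$ when $g(e)=0$. On every edge,
\begin{equation}
\label{eq:mass}
\sum_j|g^{(j)}(e)|^p=\Phi\,|g(e)|^p .
\end{equation}
The tapered pieces of a gradient need not be gradients.
The third lemma says that they are gradients up to a relative error $O(H/\ell)$.

\begin{lemma}
\label{lem:taper}
Let $p\neq2$. If $w$ are entropic Lewis weights and $g$ is a gradient, then
\[
\sum_j\norm{(I-P)g^{(j)}}_p^p\le C\,(H/\ell)^p\,\Phi\norm{g}_p^p .
\]
\end{lemma}

We will take $\ell$ proportional to $H/\epsilon$.
The magnitudes within a piece then differ by a factor $2^{O(\ell)}$, and $2^{O(\ell)}$ samples
suffice.

The proofs use the following classical results.

\begin{fact}
\label{fact:tools}
\begin{enumerate}
\item \label{item:stein} (Stein~\cite[Chapter IV]{Stein})
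Let $T_s$ be a symmetric Markov semigroup on a finite probability space whose fixed functions are
the constants. For $1<r<\infty$ and $h$ of mean zero,
\[
\norm{h}_r\le C\norm{\left(\int_0^\infty s\,|\partial_sT_sh|^2\,ds\right)^{1/2}}_r,
\]
where $C$ depends only on $r$.
\item \label{item:marc} (Marcinkiewicz)
A sublinear operator of weak type $(1,1)$ with constant $B_1$, and with $L_2$ norm at most $B_2$,
has $L_r$ norm at most $CB_1^{2/r-1}B_2^{2-2/r}$ for $1<r<2$.
\item \label{item:rosenthal}
For independent symmetric random variables $X_\alpha$, we have
$\E|\sum X_\alpha|^p\le\sum\E|X_\alpha|^p$ when $1\le p\le2$. When $p>2$, Rosenthal's
inequality~\cite{Ros} gives
$\E|\sum X_\alpha|^p\le C\sum\E|X_\alpha|^p+C(\sum\E X_\alpha^2)^{p/2}$.
\end{enumerate}
\end{fact}

\section{Existence of Entropic Lewis Weights}
\label{sec:weights}

We first bound the sum of the scores. The argument is the one in~\cite{GNS}.

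\begin{lemma}
\label{lem:sum}
For any weights $w$, we have $\sum_ew_eJ_e\le\log n$ and $\sum_ew_eR_e\le2\log n$.
\end{lemma}

\begin{proof}
Let $N(t)=\sum_{x,z}\pi_x\pi_zK_t(x,z)\log K_t(x,z)$.
As $t\to0$ this tends to $\sum_z\pi_z\log(1/\pi_z)\le\log n$, and as $t\to\infty$ it tends to $0$.
Since $\partial_tK_t(\cdot,z)=-LK_t(\cdot,z)$ has mean zero,
\[
-N'(t)=\sum_z\pi_z\langle\nabla K_t(\cdot,z),\nabla\log K_t(\cdot,z)\rangle
\ge\sum_z\pi_z\sum_ew_e\frac{D_t(e,z)^2}{M_t(e,z)} .
\]
Here we used $(a-b)(\log a-\log b)\ge2(a-b)^2/(a+b)$ for $a,b>0$.
Integrating over $t$ gives the first claim.

For the second, apply~\eqref{eq:entries}, then Cauchy--Schwarz with the second identity
in~\eqref{eq:kernel}:
\[
\sum_ew_eR_e\le2\int_0^\infty\sum_z\pi_z\Big(\sum_ew_e|D_t(e,z)|\Big)^2dt
\le2\sum_ew_eJ_e. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:existence}]
We use a fixed point, as in~\cite{OAI}.
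Let $\Delta$ be the compact convex set of probability vectors $w\ge\lambda/2$.
The matrix $P$ is continuous on $\Delta$.
The integrand defining $J_e$ is continuous in $w$ and at most $4/d_e^2$.
It also decays exponentially in $t$, uniformly on $\Delta$, because the spectral gap of $L$ is
bounded below there. Hence $J_e$ is continuous too.

Put $u_e(w)=w_e(J_e+R_e)/(6\log n)$. Lemma~\ref{lem:sum} gives $\sum_eu_e\le1/2$, so
\[
w\longmapsto u(w)+\Big(1-\sum_eu_e(w)\Big)\lambda
\]
maps $\Delta$ continuously into itself. By Brouwer's theorem it has a fixed point.
That point satisfies $u_e\le w_e$ for all $e$, which is the condition in
Definition~\ref{def:weights}.
\end{proof}

\section{$\ell_p$ Bounds for the Electrical Projection}
\label{sec:projection}

We factor the projection as
\[
P=\bigl(\nabla L^{-1/2}\bigr)\bigl(L^{-1/2}\nabla^*\bigr)
\]
and bound the two factors in $L_r$ for $1<r<2$.
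The first factor is bounded by a constant for all weights.
Only the second depends on $J_e$, and its bound at the endpoint $r=1$ involves $\sqrt{J_e}$.

We will use the Poisson semigroup $T_s=e^{-s\sqrt L}$. By subordination,
\[
T_s=\int_0^\infty\eta_s(t)\,e^{-tL}\,dt,\qquad
\eta_s(t)=\frac{s}{2\sqrt\pi}\,t^{-3/2}e^{-s^2/(4t)},
\]
where $\pi$ in this formula is the usual constant.
So $T_s$ is a symmetric Markov semigroup, and $\sqrt L$, like $L$, has nonpositive off-diagonal
entries. Direct calculation shows that
\begin{equation}
\label{eq:eta}
\int_0^\infty s\,\eta_s(t)\,ds=1,\qquad
\eta_s(t)\le s^{-2}\min\bigl(1,(t/s^2)^{-3/2}\bigr).
\end{equation}

Both bounds rely on the following decomposition, known as the divisible sandpile or the obstacle
problem (see~\cite{LP}).

\begin{lemma}
\label{lem:obstacle}
Let $Q$ be $L$ or $\sqrt L$, let $h\ge0$ be a function on $V$, and let $\theta>\norm{h}_1$.
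Then $h=\mu+Qu$ for some functions $\mu,u$ satisfying
\[
0\le\mu\le\theta,\qquad\norm{\mu}_1=\norm{h}_1,\qquad u\ge0,\qquad
\pi(u>0)\le\norm{h}_1/\theta .
\]
\end{lemma}

\begin{proof}
Minimize $\frac12\langle Qu,u\rangle+\langle\theta-h,u\rangle$ over $u\ge0$.
The minimum is attained, because $Q$ is positive definite on functions of mean zero and $\theta-h$
has positive mean.
Set $\mu=h-Qu$. The optimality conditions say that $\mu\le\theta$, with equality wherever $u>0$.
At a vertex where $u=0$ we have $Qu\le0$, so $\mu\ge0$ there as well.
Since $Qu$ has mean zero, $\norm{h}_1=\norm{\mu}_1\ge\theta\,\pi(u>0)$.
\end{proof}

The next lemma is a graph form of the Riesz transform bound conjectured by Coulhon and
Duong~\cite{CD}.
The idea of deducing such a bound from the obstacle problem for $\sqrt L$ comes from the Euclidean
work of Ouyang, Spector and Stockdale~\cite{OSS}. We claim no novelty for this step.

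\begin{lemma}
\label{lem:riesz}
For any weights, any $1<r<2$ and any $h\in\R^V$, we have
$\norm{\nabla L^{-1/2}h}_r\le C\norm{h}_r$.
\end{lemma}

\begin{proof}
Let $\mathcal R=\nabla L^{-1/2}$. It is a contraction from $L_2(\pi)$ to $L_2(w)$.
Given $h\ge0$ and $\theta>\norm{h}_1$, apply Lemma~\ref{lem:obstacle} with $Q=\sqrt L$.
Then $\mathcal Rh=\mathcal R\mu+\nabla u$.
The field $\nabla u$ is supported on edges that meet $\{u>0\}$, and these have total weight at most
$2\pi(u>0)$.
Also $\norm{\mathcal R\mu}_2^2\le\norm{\mu}_2^2\le\theta\norm{h}_1$.
Chebyshev's inequality now gives
\[
w(|\mathcal Rh|>\theta)\le3\norm{h}_1/\theta .
\]
This bound is trivial when $\theta\le\norm{h}_1$.
Splitting a general $h$ into its positive and negative parts shows that $\mathcal R$ has weak type
$(1,1)$ with an absolute constant. Part~\ref{item:marc} of Fact~\ref{fact:tools} finishes the proof.
\end{proof}

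The same decomposition gives the standard maximal inequality for $T_s$.

\begin{lemma}
\label{lem:maximal}
For $h\ge0$ let $h^*=\sup_{s>0}T_sh$. Then $\pi(h^*>3\theta)\le\norm{h}_1/\theta$ for all
$\theta>0$.
\end{lemma}

\begin{proof}
We may assume $\theta>\norm{h}_1$. Apply Lemma~\ref{lem:obstacle} with $Q=L$.
If $u(z)=0$, then for every $\tau>0$,
\[
\frac1\tau\int_0^\tau e^{-tL}h(z)\,dt\le\theta+\frac{u(z)-e^{-\tau L}u(z)}{\tau}\le\theta .
\]
By~\eqref{eq:eta}, $\eta_s$ lies below a nonincreasing function of $t$ with integral $3$.
Such a function is a mixture, of total mass $3$, of uniform densities on intervals $(0,\tau)$.
Hence $h^*(z)\le3\theta$.
\end{proof}

We can now bound the second factor.

\begin{lemma}
\label{lem:divergence}
Suppose $J_e\le J$ for every edge. Then for $1<r<2$ and any field $b$,
\[
\norm{L^{-1/2}\nabla^*b}_r\le CJ^{1/r-1/2}\norm{b}_r .
\]
\end{lemma}

\begin{proof}
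Let $h=L^{-1/2}\nabla^*b$. It has mean zero, and $\partial_sT_sh=-T_s\nabla^*b$.
By part~\ref{item:stein} of Fact~\ref{fact:tools}, it suffices to bound the $L_r$ norm of the
sublinear operator
\[
\mathcal Gb=\left(\int_0^\infty s\,|T_s\nabla^*b|^2\,ds\right)^{1/2}.
\]
Diagonalizing $L$ gives $\norm{\mathcal Gb}_2=\frac12\norm{h}_2=\frac12\norm{Pb}_2\le\norm{b}_2$.

For the weak type bound, define two nonnegative functions on $V$:
\[
a(x)=\frac1{2\pi_x}\sum_{e\ni x}w_e|b_e|,\qquad
\psi(z)=\sum_ew_e|b_e|\int_0^\infty\frac{D_t(e,z)^2}{M_t(e,z)}\,dt .
\]
Then $\norm{a}_1=\norm{b}_1$ and $\norm{\psi}_1=\sum_ew_e|b_e|J_e\le J\norm{b}_1$.
Moreover, $\sum_ew_e|b_e|M_t(e,z)=e^{-tL}a(z)$.
By~\eqref{eq:kernel} and Cauchy--Schwarz over the pair $(t,e)$,
\begin{align*}
|T_s\nabla^*b(z)|^2
&=\Big|\int_0^\infty\eta_s(t)\sum_ew_eb_eD_t(e,z)\,dt\Big|^2\\
&\le T_sa(z)\cdot\int_0^\infty\eta_s(t)\sum_ew_e|b_e|\frac{D_t(e,z)^2}{M_t(e,z)}\,dt .
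\end{align*}
Bound $T_sa$ by $a^*$, multiply by $s$, and integrate using the identity in~\eqref{eq:eta}.
This gives the pointwise inequality
\[
(\mathcal Gb)^2\le a^*\,\psi .
\]
Lemma~\ref{lem:maximal} and Markov's inequality then imply
\[
\pi(\mathcal Gb>\theta)\le\pi\bigl(a^*>\theta/\sqrt J\bigr)+\pi\bigl(\psi>\theta\sqrt J\bigr)
\le\frac{4\sqrt J\norm{b}_1}{\theta}.
\]
By part~\ref{item:marc} of Fact~\ref{fact:tools}, the $L_r$ norm of $\mathcal G$ is at most
$C(\sqrt J)^{2/r-1}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:projection}]
For $1<r<2$, compose Lemma~\ref{lem:riesz} with Lemma~\ref{lem:divergence}, taking $J=6\log n$.
For $r=2$, $P$ is a contraction. The case $r>2$ follows by duality, because $P$ is self-adjoint and
$|1/2-1/r|$ takes the same value at conjugate exponents.
\end{proof}

\section{Tapering Gradients}
\label{sec:taper}

Lemma~\ref{lem:taper} is a commutator estimate of the kind studied in real interpolation
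by Jawerth, Rochberg and Weiss~\cite{JRW}. We prove it directly from Lemma~\ref{lem:projection}.

\begin{proof}[Proof of Lemma~\ref{lem:taper}]
Choose $1<r_0<p<r_1<\infty$, both on the same side of $2$ as $p$, with $1/r_0+1/r_1=2/p$. Let
\[
\beta=p/r_0-1=1-p/r_1>0,\qquad H_\nu=(\log n)^{|1/2-1/r_\nu|}\quad(\nu=0,1).
\]
Then $H_0H_1=H^2$, and $I-P$ has norm at most $CH_\nu$ on $L_{r_\nu}(w)$.

Let $g[i]$ be the restriction of $g$ to the edges with $2^i\le|g(e)|<2^{i+1}$, and put
$h_i=(I-P)g[i]$. Only finitely many $h_i$ are nonzero, and $\sum_ih_i=0$ because $g$ is a gradient.
Define the fields
\[
A_0=\Big(\sum_i|2^{i\beta}h_i|^{r_0}\Big)^{1/r_0},\qquad
A_1=\Big(\sum_i|2^{-i\beta}h_i|^{r_1}\Big)^{1/r_1}.
\]
Since $\beta r_0=p-r_0$ and $-\beta r_1=p-r_1$, for $\nu=0,1$ we have
\begin{equation}
\label{eq:A}
\norm{A_\nu}_{r_\nu}^{r_\nu}
\le CH_\nu^{r_\nu}\sum_i2^{i(p-r_\nu)}\norm{g[i]}_{r_\nu}^{r_\nu}
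\le CH_\nu^{r_\nu}\norm{g}_p^p .
\end{equation}

Fix an edge $e$ on which some $h_i$ is nonzero.
We have $|h_i(e)|\le\min(2^{-i\beta}A_0(e),\,2^{i\beta}A_1(e))$.
If $i_0$ is an integer nearest to the point where these two bounds cross, then
\[
|h_i(e)|\le C\,2^{-\beta|i-i_0|}\sqrt{A_0(e)A_1(e)} .
\]
Using $g^{(j)}=\sum_i\varphi(i+j)g[i]$ and $\sum_ih_i=0$, we can write
\[
(I-P)g^{(j)}(e)=\sum_i\bigl(\varphi(i+j)-\varphi(i_0+j)\bigr)h_i(e).
\]
As a sequence in $j$, the difference $\varphi(i+j)-\varphi(i_0+j)$ has $\ell_p$ norm at most
$|i-i_0|(2\ell)^{1/p}/\ell$. The triangle inequality in $\ell_p$ therefore gives
\[
\sum_j|(I-P)g^{(j)}(e)|^p\le C\ell^{1-p}\bigl(A_0(e)A_1(e)\bigr)^{p/2}.
\]
This also holds on the remaining edges, where the left side is zero.

Now average over $e$. H\"older's inequality with exponents $2r_0/p$ and $2r_1/p$, together
with~\eqref{eq:A}, bounds the average of $(A_0A_1)^{p/2}$ by
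$C(H_0H_1)^{p/2}\norm{g}_p^p=CH^p\norm{g}_p^p$.
The lemma follows because $\ell\le2^p\Phi$.
\end{proof}

\section{A Sampling Algorithm for General $\ell_p$}
\label{sec:algorithm}

Fix $p\ne2$. Any $n$ points in $L_p$ embed isometrically into $\ell_p^m$ with
$m=\binom n2$~\cite{Ball}, so we may assume that we are given distinct points
$x_1,\dots,x_n\in\ell_p^m$.
Let $G$ be the complete graph on $\{1,\dots,n\}$, with length $\norm{x_i-x_{i'}}_p$ on the edge
$ii'$. Let $g_s$ be the gradient of the $s$th coordinate. Then
\begin{equation}
\label{eq:unit}
\sum_{s=1}^m|g_s(e)|^p=1\qquad\text{for every edge }e.
\end{equation}

An \emph{index} is a pair $\alpha=(s,j)$ for which $g_s^{(j)}$ is not identically zero.
It has a field and a sampling probability,
\[
u_\alpha=2^jg_s^{(j)},\qquad q_\alpha=2^{-jp}.
\]
We call $\alpha$ \emph{active} at $e$ if $u_\alpha(e)\ne0$.
In that case $2^\ell<2^j|g_s(e)|<2^{3\ell}$. Since $|g_s(e)|\le1$, this forces $j>\ell$, so
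$q_\alpha<1$.
There are at most $\ell mn^2$ indices.
By~\eqref{eq:mass},~\eqref{eq:unit} and summation of a geometric series in $j$, every edge satisfies
\begin{equation}
\label{eq:atoms}
\sum_\alpha q_\alpha|u_\alpha(e)|^p=\Phi,\qquad
|u_\alpha(e)|\le2^{3\ell},\qquad
\sum_{\alpha\text{ active at }e}q_\alpha\le\rho:=2^{1-\ell p}.
\end{equation}

The algorithm is shown in Figure~\ref{fig:algorithm}.
It samples fields that have the correct $p$th moment on every edge, and then fits gradients to them.
The entropic Lewis weights appear only in the analysis, so they never need to be computed.

\begin{figure}[ht]
\begin{center}
\fbox{\begin{minipage}{0.93\textwidth}
$Y=\textsc{SampleField}(x,p,\ell)$
\begin{enumerate}
\item Independently for each index $\alpha$, let $\xi_\alpha$ be a uniformly random sign with
probability $q_\alpha$, and $0$ otherwise. Let $S=\sum_\alpha\xi_\alpha u_\alpha$.
\item For each edge $e$, set $Y(e)=S(e)$ if exactly one term $\xi_\alpha u_\alpha(e)$ is nonzero,
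and $Y(e)=0$ otherwise. Return $Y$.
\end{enumerate}
$y=\textsc{ReduceDimension}(x,p,\ell,k)$
\begin{enumerate}
\item Draw $Y_1,\dots,Y_k$ independently from $\textsc{SampleField}(x,p,\ell)$.
\item Find $f_1,\dots,f_k\in\R^n$ that approximately minimize the convex function
\[
\max_e\ \frac1{k\Phi}\sum_{t=1}^k|\nabla f_t(e)-Y_t(e)|^p .
\]
\item Return $y_i=(k\Phi)^{-1/p}\bigl(f_1(i),\dots,f_k(i)\bigr)$ for $i=1,\dots,n$.
\end{enumerate}
\end{minipage}}
\end{center}
\caption{Dimension reduction by sampling and fitting}
\label{fig:algorithm}
\end{figure}

We first record the moments of the sampled field.

\begin{lemma}
\label{lem:moments}
On every edge $e$,
\[
|Y(e)|\le2^{3\ell},\qquad(1-\rho)\Phi\le\E|Y(e)|^p\le\Phi,\qquad\E|S(e)-Y(e)|^p\le C\rho\Phi .
\]
\end{lemma}

\begin{proof}
The first bound is immediate from~\eqref{eq:atoms}.
For $\alpha$ active at $e$, let $N_\alpha$ count the other indices $\alpha'$ that are active at $e$
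and have $\xi_{\alpha'}\ne0$.
It is independent of $\xi_\alpha$, and $\Pr(N_\alpha\ge t)\le\rho^t/t!$.
The second claim follows from
\[
\E|Y(e)|^p=\sum_\alpha q_\alpha|u_\alpha(e)|^p\Pr(N_\alpha=0).
\]
The values $S(e)$ and $Y(e)$ differ only when $N\ge2$ terms are nonzero, and then
$|S(e)|^p\le N^{p-1}\sum_\alpha|\xi_\alpha u_\alpha(e)|^p$. Hence
\[
\E|S(e)-Y(e)|^p\le\sum_\alpha q_\alpha|u_\alpha(e)|^p\sum_{t\ge1}(1+t)^{p-1}\frac{\rho^t}{t!}
\le C\rho\Phi. \qedhere
\]
\end{proof}

Next we show that $Y$ is close to a bounded random gradient on all edges at once.

\begin{lemma}
\label{lem:fit}
Suppose $\ell\ge H$, and let $B=6\cdot2^{3\ell}\log n$.
There is a gradient $F$, given as a function of the variables $\xi_\alpha$, such that every edge
satisfies
\[
|F(e)|\le B\qquad\text{and}\qquad\E|F(e)-Y(e)|^p\le(CH/\ell)^p\,\Phi .
\]
\end{lemma}

\begin{proof}
The probability space is finite, so the random gradients bounded by $B$ form a compact convex set.
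The quantity $\sum_e\lambda_e\E|F(e)-Y(e)|^p$ is continuous, convex in $F$ and linear in the
probability vector $\lambda$.
By the minimax theorem, it suffices to make it small for each $\lambda$ separately, and by
continuity we may take $\lambda$ strictly positive.

Choose entropic Lewis weights $w\ge\lambda/2$ by Lemma~\ref{lem:existence}, and set $F=PY$.
Then $|F(e)|\le R_e2^{3\ell}\le B$.
It remains to bound $\E\norm{(I-P)Y}_p^p$, which we do by writing $Y=S-(S-Y)$.

The absolute row sums of $I-P$ are at most $7\log n$.
By Minkowski's inequality and Lemma~\ref{lem:moments},
\begin{equation}
\label{eq:collision}
\E\norm{(I-P)(S-Y)}_p^p\le C(\log n)^p\rho\,\Phi .
\end{equation}

Now let $z_\alpha=(I-P)u_\alpha$, so that $(I-P)S=\sum_\alpha\xi_\alpha z_\alpha$.
Lemma~\ref{lem:taper} and~\eqref{eq:unit} give
\begin{equation}
\label{eq:pth}
\sum_\alpha q_\alpha\norm{z_\alpha}_p^p=\sum_s\sum_j\norm{(I-P)g_s^{(j)}}_p^p\le C(H/\ell)^p\Phi .
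\end{equation}
For $p<2$, this bounds $\E\norm{(I-P)S}_p^p$ by part~\ref{item:rosenthal} of Fact~\ref{fact:tools}.
For $p>2$ we also need the variance term.
H\"older's inequality and~\eqref{eq:atoms} give
$(\sum_\alpha q_\alpha u_\alpha(e)^2)^{1/2}\le\Phi^{1/p}\rho^{\gamma}$ on every edge.
Applying Minkowski's inequality with the row sums again, we get
\begin{equation}
\label{eq:variance}
\Big(\sum_\alpha q_\alpha z_\alpha(e)^2\Big)^{p/2}\le(7\rho^{\gamma}\log n)^p\,\Phi .
\end{equation}

Finally, $\rho$ decays exponentially in $\ell$, so both $\rho^{1/p}$ and $\rho^\gamma$ are at most
$C\ell^{-1/\gamma}$.
Since $\ell\ge H$, we have $\ell^{-1/\gamma}\log n=(H/\ell)^{1/\gamma}\le H/\ell$.
Thus~\eqref{eq:collision},~\eqref{eq:pth} and~\eqref{eq:variance} are each at most
$C(H/\ell)^p\Phi$. As $\lambda\le2w$, this proves the lemma.
\end{proof}

Sampling from this distribution gives the main theorem.

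\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\delta=\epsilon/20$ and $\ell=\lceil C'H/\delta\rceil$.
Here $C'\ge2$ depends only on $p$, and is large enough that the error in Lemma~\ref{lem:fit} is at
most $\delta^p\Phi$. Note that $\rho\le\delta$. Take
\[
k=\left\lceil2(2B/\delta)^{2p}\log n\right\rceil .
\]
Then $\log k\le C(\ell+\log\log n+\log(1/\delta))\le CH/\epsilon$, as required.

Let $F_t$ be the gradient that Lemma~\ref{lem:fit} associates with the $t$th sample.
For each edge, both $|Y_t(e)|^p$ and $|F_t(e)-Y_t(e)|^p$ lie in $[0,(2B)^p]$.
By Hoeffding's inequality, the average of either one over $t$ is within
$\delta^p\le\delta^p\Phi$ of its expectation, except with probability $2n^{-4}$.
A union bound shows that with probability at least $1-1/n$, every edge satisfies
\[
1-2\delta\le\frac1{k\Phi}\sum_t|Y_t(e)|^p\le1+\delta,\qquad
\frac1{k\Phi}\sum_t|F_t(e)-Y_t(e)|^p\le2\delta^p .
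\]

Each $F_t$ is a gradient, so on this event the convex program has optimum at most $2\delta^p$.
Solving it to additive error $\delta^p$ gives a solution of value at most $3\delta^p$.
For the edge $e=ii'$, the triangle inequality in $\ell_p^k$ then yields
\[
\frac{\norm{y_i-y_{i'}}_p}{\norm{x_i-x_{i'}}_p}
=\Big(\frac1{k\Phi}\sum_t|\nabla f_t(e)|^p\Big)^{1/p}\in[1-5\delta,\,1+4\delta].
\]
The distortion is at most $(1+4\delta)/(1-5\delta)\le1+\epsilon$.

For fixed $p$ and $\epsilon$ we have $k=n^{o(1)}$, and the number of indices is polynomial in $n$
and $m$.
The convex program has $nk$ variables.
After fixing $f_t(1)=0$, the bound on $Y_t$ confines its near-optimal solutions to a box with
polynomial bit size, so the ellipsoid method solves it in polynomial time.
\end{proof}

\appendix

\section{A Lower Bound for Projections onto Gradients}
\label{sec:lower}

We prove the second half of Theorem~\ref{thm:projection}.
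The construction discretizes a badly complemented subspace built from a Hadamard matrix, following
ideas of Sobczyk~\cite{Sob} and of Johnson, Lindenstrauss and Schechtman~\cite{JLS}.

Let $N\ge2$ be a power of two.
Let $h_1,\dots,h_N\in\{\pm1\}^N$ be the rows of the symmetric Sylvester--Hadamard matrix, and let
$O$ be that matrix divided by $\sqrt N$, so that $O^2=I$.
Let $M=\lceil8N^{2+1/(p-1)}\rceil$ and $X=\{1,\dots,M\}^N$.
For each $x\in X$ and each direction $v\in\{e_1,\dots,e_N,h_1,\dots,h_N\}$, the graph has the edge
$(x+v,x)$. Its length is $1$ if $v$ is a basis vector and $\sqrt N$ otherwise.
The graph is connected and has between $M^N$ and $(M+2)^N$ vertices, so
$N\ge c_p\log n/\log\log n$.

Write the entries of a field as $b(x,v)$, and normalize the $\ell_p$ norm as
$\norm{b}^p=|X|^{-1}\sum_{x,v}|b(x,v)|^p$.
Averaging over $x$ gives a vector $\bar b=(\bar b_1,\bar b_2)\in\R^N\times\R^N$, whose halves
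correspond to the directions $e_i$ and $h_i$. It satisfies $\norm{\bar b}_p\le\norm{b}$.

\begin{lemma}
\label{lem:average}
If $b$ is a gradient, then $\norm{\bar b_2-O\bar b_1}_p\le\norm{b}$.
\end{lemma}

\begin{proof}
For $x\in\{2,\dots,M-1\}^N$, walk from $x$ to $x+h_i$ one coordinate at a time. This gives
\[
\sqrt N\,b(x,h_i)=\sum_jh_{ij}\,b(x+o_{ij},e_j),
\]
where the offsets $o_{ij}\in\{-1,0,1\}^N$ do not depend on $x$.
Sum this identity over all such $x$.
It follows that $(\bar b_2-O\bar b_1)_i$ is a linear combination, with coefficients of magnitude at
most $1/|X|$, of the entries $b(x,v)$ with $x\notin\{3,\dots,M-2\}^N$.
There are at most $8N^2|X|/M$ such entries.
By H\"older's inequality,
\[
|(\bar b_2-O\bar b_1)_i|\le(8N^2/M)^{1-1/p}\norm{b}\le N^{-1/p}\norm{b}. \qedhere
\]
\end{proof}

Now let $\Pi$ be a projection onto the gradients, with norm $\Lambda$.
For $(u,u')\in\R^N\times\R^N$, let $c(u,u')$ be the field equal to $u_i$ in direction $e_i$ and to
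$u'_i$ in direction $h_i$. Its norm is $\norm{(u,u')}_p$.
Define $N\times N$ matrices $A$ and $A'$ by
\[
\overline{\Pi c(u,u')}_1=Au+A'u' .
\]
Then $\norm{A'}_{p\to p}\le\Lambda$, and Lemma~\ref{lem:average} gives
$\norm{OA}_{p\to p}\le2\Lambda$.
The field $c(u,Ou)$ is the gradient of $x\mapsto\langle u,x\rangle$, so $\Pi$ fixes it.
Hence $A+A'O=I$.

Every $N\times N$ matrix $Z$ satisfies $|\tr(OZ)|\le N^{1-\gamma}\norm{Z}_{p\to p}$.
To see this, write the trace as $\sum_i\langle Oe_i,Ze_i\rangle$ if $p\le2$ and as
$\sum_i\langle e_i,ZOe_i\rangle$ if $p>2$, and apply H\"older's inequality to each term.
Therefore
\[
N=\tr(O\cdot OA)+\tr(OA')\le3N^{1-\gamma}\Lambda .
\]
So $\Lambda\ge N^\gamma/3\ge c_p(\log n/\log\log n)^\gamma$, which completes the proof of
Theorem~\ref{thm:projection}. \qed

\end{document}
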